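\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Ex}[Lemma]{Example}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\partial}
\newcommand{\HFh}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFr}{HF_{\mathrm{red}}}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-separating contact hypersurfaces and singularity links]
{Non-Separating Contact Hypersurfaces and\\ Links of Surface Singularities}
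\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which links of normal complex surface singularities embed as
non-separating contact type hypersurfaces in closed symplectic $4$--manifolds.
For a link $M$, such an embedding exists if and only if $M$ is a component of
a disconnected convex boundary, if and only if it is one end of a Liouville
domain $[0,1]\times M$, if and only if its reduced Heegaard Floer homology is
nonzero. The answer can be read off from the resolution graph. For a rational
homology sphere it is positive exactly when the singularity is not rational,
and for a Gorenstein singularity exactly when it is neither simple nor simple
elliptic. This settles one question of Albers, Bramham and Wendl for all
singularity links, and answers a second.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $(M,\xi)$ be a closed connected contact $3$--manifold. We call it
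\emph{co-fillable} if it is one of at least two boundary components of a
compact connected symplectic manifold with convex boundary. A construction of
Etnyre \cite[Example~1.3]{ABW} turns such a manifold into a closed symplectic
$4$--manifold in which $(M,\xi)$ is a non-separating hypersurface of contact
type. Albers, Bramham and Wendl \cite{ABW} found obstructions to
non-separating embeddings, and they asked two questions about the manifolds
that admit one. Can such a manifold fail to be co-fillable? Can it also embed,
with contact type, in a rational or ruled surface?

In this paper we solve the embedding problem for links of normal complex
surface singularities, always with their canonical contact structures. Let
$E=\sum E_v$ be the exceptional divisor of a good resolution and $K$ the
canonical class. The resolution graph $\Gamma$ has a vertex for each $E_v$,
labelled by its genus and self-intersection number, and an edge for each node
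of~$E$. It determines the link as a contact manifold \cite{CNP}.

\begin{Def}\label{def:polar}
A \emph{polar cycle} is a nonzero divisor $A=\sum a_vE_v$, with integers
$a_v\ge0$, such that
\[
(K+E+A)\cdot E_v\ \ge\ 0\qquad\text{whenever } a_v>0 .
\]
\end{Def}

This is a condition on $\Gamma$ alone. It is the numerical trace left by a
meromorphic $2$--form with a pole of order $a_v+1\ge2$ along these curves.
Below, $\HFr$ denotes reduced Heegaard Floer homology with untwisted
coefficients in $\F=\Z/2$.

\begin{Thm}\label{thm:main}
For the link $(M,\xi)$ of a normal surface singularity, the following are
equivalent:
\begin{enumerate}
\item $(M,\xi)$ has a non-separating contact type embedding into a closed
symplectic $4$--manifold.
\item $(M,\xi)$ is co-fillable.
\item $[0,1]\times M$ carries the structure of a Liouville domain with
$(M,\xi)$ as a boundary component.
\item $(M,\xi)$ has a convex filling with $b_2^+>0$.
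\item $\HFr(M)\ne0$.
\item $\Gamma$ is not a tree, or it carries a polar cycle.
\end{enumerate}
\end{Thm}

No assumption is made on $b_1(M)$. The equivalence of (1) and (2) answers the
first question of \cite{ABW} negatively within this class. In two cases
condition (6) reduces to a classical one.

\begin{Cor}\label{cor:rational}
If all curves $E_v$ are rational, for instance if $M$ is a rational homology
sphere, then the conditions of Theorem~\ref{thm:main} hold if and only if the
singularity is not rational.
\end{Cor}

\begin{Cor}\label{cor:gorenstein}
The conditions of Theorem~\ref{thm:main} hold whenever the geometric genus
satisfies $2p_g>b_1(M)$. For a Gorenstein singularity, in particular for an
isolated hypersurface singularity in $\C^3$, they hold if and only if the
singularity is neither simple nor simple elliptic.
\end{Cor}

The two excluded families are those whose fillings were classified by Ohta
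and Ono \cite{OO1,OO2}. For any other hypersurface singularity the fillings
are as complicated as they could be.

\begin{Cor}\label{cor:dichotomy}
For every singularity link $(M,\xi)$, either all convex fillings have
$b_2^+=0$, or every convex filling of every contact $3$--manifold embeds
symplectically in some convex filling of $(M,\xi)$.
\end{Cor}

\begin{Ex}\label{ex:basic}
A single curve of genus $g$ and self-intersection $-b$ carries a polar cycle
if and only if $b\le2g-2$. Next, let $\Gamma_r$ consist of a $(-1)$--sphere
meeting three disjoint spheres of self-intersections $-2$, $-3$ and $-r$,
where $r\ge7$. The central sphere is a polar cycle. The link of $\Gamma_7$ is
the Brieskorn sphere $\Sigma(2,3,7)$.
\end{Ex}

It was suspected in \cite{ABW} that the second question has a negative
answer. The answer is positive.

\begin{Cor}\label{cor:question}
Infinitely many contact $3$--manifolds, among them $\Sigma(2,3,7)$, have both
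a contact type embedding into a rational surface and a non-separating contact
type embedding into another closed symplectic $4$--manifold.
\end{Cor}

Liouville domains with disconnected boundary were discovered by McDuff
\cite{McD}. Geiges \cite{Ge} and Mitsumatsu \cite{Mi} constructed them on
$[0,1]\times M$ for quotients $M$ of $\widetilde{SL}_2$ and of
$\mathrm{Sol}$, and Kasuya and Oba \cite{KO} recently used these homogeneous
models to produce infinitely many fillings of links such as those of cusp
singularities. The homogeneous models would also suffice for
Corollary~\ref{cor:question}.

For rational homology spheres, N\'emethi \cite{N1,N2} proved that a link is an
L--space if and only if the singularity is rational, and that it has a taut
foliation otherwise. By work of Massoni \cite{Massoni}, such a foliation
yields a Liouville structure on $[0,1]\times M$, but this route does not
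identify either end with~$\xi$. Bodn\'ar and Plamenevskaya \cite{BP} showed
that the contact invariant of $\xi$ detects rationality, and Mukherjee
\cite{Mu} that L--spaces separate in closed symplectic $4$--manifolds. What is
new in Theorem~\ref{thm:main} is the construction for the canonical contact
structure on an arbitrary graph, and the vanishing theorem which shows that
the construction is sharp. The latter extends N\'emethi's L--space theorem to
curves of positive genus.

Here is the idea. To make both ends of a piece of the symplectization convex,
it is enough to find a \emph{negative} contact form that is positive on the
Reeb vector field. A polar cycle provides a smooth imitation of a meromorphic
$2$--form. Contracting it with the Reeb field and taking the real part gives a
$1$--form which the poles force to twist negatively, and a perturbation of it
has the required properties. If $\Gamma$ is a tree without polar cycles, we
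trade the genus of one curve for a change in its self-intersection number, and
use immersed curves to bound the rank of Floer homology.

\subsection{Open questions}

We do not settle the first question of \cite{ABW} for arbitrary contact
manifolds, nor the conjecture made there that every contact type hypersurface
in a closed symplectic $4$--manifold is fillable. Theorem~\ref{thm:main}
suggests a version of the L--space conjecture that has content also when
$b_1>0$.

\begin{Question}
If $M$ is closed and irreducible with $\HFr(M)\neq0$, is $[0,1]\times M$ a
Liouville domain?
\end{Question}

\begin{Question}
Which links of isolated singularities of higher dimension are co-fillable?
\end{Question}

\section{Contact forms on plumbed manifolds}\label{sec:plumbing}

\subsection{Technical background}\label{subsec:background}

Write $g_v$ for the genus of $E_v$, $b_v=-E_v^2$, and $d_v$ for the number of
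edges at~$v$. Then $K\cdot E_v=2g_v-2+b_v$, and we put
\begin{equation}\label{eq:delta}
\delta_v(A):=(K+E+A)\cdot E_v=2g_v-2+d_v+A\cdot E_v .
\end{equation}
By Grauert's criterion, every connected graph with negative definite
intersection form is a resolution graph.

We use the following description of $M$ as a plumbing. Let $\Sigma_v$ be $E_v$
with a small disk removed around each node, and let $M_v\to\Sigma_v$ be the
unit normal circle bundle. At a node $e\in E_v\cap E_w$ choose local equations
$z_v,z_w$ of the two curves, with arguments $\theta_v,\theta_w$. The pieces
$M_v$ and $M_w$ are joined by a \emph{neck} $T_e=[0,1]\times T^2$ with
coordinates $(s,\theta_v,\theta_w)$, oriented by
$\vol=ds\wedge d\theta_v\wedge d\theta_w$. The coordinates extend slightly
past $s=0$ into $M_v$, where $\theta_v$ is the fiber angle and
$\log z_w=-s+i\theta_w+\mathrm{const}$ is a coordinate on the base. They also
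extend past $s=1$ into $M_w$, where $\theta_w$ is the fiber angle and
$\log z_v=s+i\theta_v+\mathrm{const}$.

On a neck, the form $\gamma=p(s)\,d\theta_v+q(s)\,d\theta_w$ satisfies
\begin{equation}\label{eq:neck}
\gamma\wedge d\gamma=(p'q-pq')\,\vol .
\end{equation}
If $\gamma$ is a connection form on $M_v$ that restricts to
$d\theta_v+x_{v,e}\,d\theta_w$ on the boundary torus at $e$, then
\begin{equation}\label{eq:curvature}
\int_{\Sigma_v}d\gamma=2\pi\Big(b_v-\sum_e x_{v,e}\Big).
\end{equation}
A connection given near $\p M_v$, with curvature of the same strict sign as
the right hand side, therefore extends to one whose curvature has that sign
everywhere.

Fix a nondecreasing function $\tau:[0,1]\to[0,\pi/2]$ that equals $0$ near $0$
and $\pi/2$ near~$1$. Negative definiteness gives numbers $m_v>0$ with
$(\sum m_wE_w)\cdot E_v<0$ for all~$v$. On $T_e$ let
$\lambda=p\,d\theta_v+q\,d\theta_w$, where
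\[
p'=\kappa\sin\tau,\qquad q'=-\kappa\cos\tau,\qquad p(0)=m_v,\qquad q(1)=m_w .
\]
For small $\kappa>0$, \eqref{eq:curvature} lets us extend $\lambda$ over $M_v$
as $m_v$ times a connection of positive curvature. The result is a positive
contact form. Its Reeb vector field $R$ is positively tangent to the fibers on
each $M_v$, and on $T_e$ it is a positive multiple of
\begin{equation}\label{eq:reeb}
\cos\tau\,\p_{\theta_v}+\sin\tau\,\p_{\theta_w}.
\end{equation}
Hence $\lambda$ is adapted to the horizontal open books of \cite{CNP}, whose
bindings are unions of fibers, and so $\ker\lambda$ is isomorphic to the
canonical contact structure. See also \cite{GS,PS}.

\subsection{A criterion for convexity}

The next lemma is a variant of a construction of Eliashberg and Thurston
\cite{ET}; compare \cite{Mi,Massoni}.

\begin{Lemma}\label{lemma:criterion}
Let $\lambda$ be a positive contact form on a closed oriented $3$--manifold
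$M$, with Reeb field $R$. Suppose that a $1$--form $\alpha$ satisfies
$\alpha\wedge d\alpha<0$ and $\alpha(R)>0$. Then $[0,1]\times M$ is a Liouville
domain whose Liouville form restricts to a positive multiple of $\lambda$ on
$\{1\}\times M$.
\end{Lemma}

\begin{proof}
Choose $\epsilon>0$ such that $\lambda\wedge(d\lambda-c\,d\alpha)>0$ for
$0\le c\le\epsilon$. Choose $C>\epsilon$ such that $\lambda-C\alpha$ is a
negative contact form. Let $f(t)$ equal $1$ on $[0,\frac13]$ and have $f'>0$
afterwards. Let $h(t)$ have $h'<0$ on $[0,\frac23)$ and vanish afterwards,
with $h(0)=C$ and $h(\frac13)=\epsilon$. For $\Lambda=f\lambda-h\alpha$,
\[
\tfrac12(d\Lambda)^2=dt\wedge\big[f'\,\lambda\wedge(f\,d\lambda-h\,d\alpha)
+|h'|\,\alpha\wedge(f\,d\lambda-h\,d\alpha)\big].
\]
The first term is positive wherever $f'>0$. The second is positive wherever
$h'<0$, since $\alpha\wedge d\lambda=\alpha(R)\,\lambda\wedge d\lambda$. So
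$d\Lambda$ is symplectic. Finally, $\Lambda$ restricts to a positive contact
form at $t=1$ and to a negative one at $t=0$, which says that the Liouville
field points outward at both ends.
\end{proof}

Theorem~\ref{thm:main} rests on the following two statements, proved in
\S\ref{sec:polar} and \S\ref{sec:floer}.

\begin{Thm}\label{thm:construction}
If $\Gamma$ is not a tree or carries a polar cycle, then there is a $1$--form
$\alpha$ on $M$ with $\alpha\wedge d\alpha<0$ and $\alpha(R)>0$, where $R$ is
the Reeb field of \S\ref{subsec:background}.
\end{Thm}

\begin{Thm}\label{thm:vanishing}
If $\Gamma$ is a tree without polar cycles, then $\HFr(M)=0$.
\end{Thm}

\section{Polar cycles and negative contact forms}\label{sec:polar}

We will find $\alpha$ in the form $\mu+\epsilon\beta$, with $\mu(R)=0$ and
$\beta(R)>0$.

\begin{Lemma}\label{lemma:perturb}
For $1$--forms $\mu,\beta$ and a volume form $\vol$ on a closed
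$3$--manifold, write
\[
\mu\wedge d\mu=-F\,\vol,\qquad
\mu\wedge d\beta+\beta\wedge d\mu=G\,\vol,\qquad
\beta\wedge d\beta=-H\,\vol .
\]
Suppose that $F\ge0$, and that $H>0$ and $G^2\le FH$ on an open neighborhood
$\mathcal U$ of $\{F=0\}$. Then $\mu+\epsilon\beta$ is a negative contact form
for all small $\epsilon>0$.
\end{Lemma}

\begin{proof}
We need $F-\epsilon G+\epsilon^2H>0$. On $\mathcal U$ this holds for every
$\epsilon>0$, because $\epsilon|G|\le\frac12(F+\epsilon^2H)$. Outside
$\m
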